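\documentclass{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jj}{\mathbf j}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{On the ergodic hierarchy for smooth maps with a single zero Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A weakly mixing volume-preserving diffeomorphism without zero Lyapunov exponents is Bernoulli. We show that a single zero exponent destroys this implication, already in dimension three. For every $\lambda>0$ and every rank-one transformation $T$ whose cutting numbers are subpolynomial in its heights, we construct a $C^\infty$ volume-preserving diffeomorphism of the three-torus that has spectrum $(\lambda,0,-\lambda)$ and is isomorphic to the product of $T$ with a Bernoulli shift. In particular, smooth three-dimensional maps of positive entropy can be mixing without being Kolmogorov, and weakly mixing without being mixing.
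\end{abstract}

\maketitle

\section{Introduction}

The ergodic hierarchy sorts measure-preserving maps by how thoroughly they forget their past. A map is {\it ergodic} if time averages agree almost everywhere with space averages. It is {\it weakly mixing} if the absolute values of correlations tend to zero on average, and {\it mixing} if they tend to zero. It is a {\it K-system} if its largest factor of zero entropy, the {\it Pinsker factor}, is trivial \cite{RS}. It is {\it Bernoulli} if it is isomorphic to the shift on a sequence of independent, identically distributed symbols. Each of these properties implies the preceding ones.

Van Beijeren \cite{vB} stressed that positive entropy does not give a system a high place in this list. (He calls every system of positive entropy a K-system; we keep the standard meaning.) His example is the product of the baker map with a map $f$ of the interval, which is three-dimensional and no more mixing than $f$. He proposed to base finer statements on the Lyapunov spectrum, and especially on the directions with exponent zero.

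For smooth systems without such directions the question is settled. By Pesin's theorem \cite{Pesin}, an ergodic volume-preserving $C^2$ diffeomorphism without zero exponents cyclically permutes finitely many sets, on each of which a power of the map is Bernoulli. Weak mixing then implies the Bernoulli property. Luo and Yang \cite{LY} recently proved this implication for hyperbolic SRB measures of flows. With {\it two} zero exponents the hierarchy no longer collapses. One may multiply an Anosov map by a surface map that is only weakly mixing \cite{AK} or only mixing \cite{Koch}, and there are K-systems that are not Bernoulli \cite{KRV}. These examples have dimension four.

The case of {\it one} zero exponent, which is the case of van Beijeren's example, cannot be reached by such products. A length-preserving diffeomorphism $f$ of the circle is an isometry, and even an interval exchange is never mixing \cite{KatokIET}. Weakly mixing isometric extensions of Bernoulli shifts are Bernoulli \cite{Rud}. The difficulty of dimension three is discussed in \cite{KRV}. To our knowledge, no weakly mixing volume-preserving diffeomorphism with positive entropy and a nontrivial Pinsker factor has been exhibited in dimension three, or with only one zero exponent in any dimension.

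Here we construct such maps, with a prescribed Pinsker factor. Recall that a {\it rank-one} transformation is built from a sequence of towers. The $n$th tower, of height $h_n$, is cut into $p_n\ge2$ equal columns, $s_{n,i}\ge0$ spacer levels are put on column $i$, and the columns are stacked. Thus
\[
h_{n+1}=p_nh_n+s_n,\qquad s_n=\sum_{i=0}^{p_n-1}s_{n,i}.
\]
We always assume that the total measure is finite, that is, $h_n/(p_0\cdots p_{n-1})$ is bounded. Such a transformation is ergodic and has entropy zero.

\medskip\noindent
{\bf Theorem.} {\it Let $T$ be a rank-one transformation with
\be
\log p_n/\log h_n\to0,
\label{sub}
\ee
and let $\lambda>0$. There is a $C^\infty$ diffeomorphism $F$ of $\T^3$ that preserves Lebesgue measure, has Lyapunov exponents $\lambda,0,-\lambda$ almost everywhere, and is isomorphic to the product of $T$ with the Bernoulli shift of entropy $\lambda$.}
\medskip

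The Pinsker factor of $F$ is $T$, and $F$ is mixing or weakly mixing exactly when $T$ is. Condition (\ref{sub}) holds for Chacon's transformation, which has bounded $p_n$ and is weakly mixing but not mixing \cite{Chacon}. It also holds for the staircase $p_n=n+2$, $s_{n,i}=i$, which is mixing \cite{Adams}.

\medskip\noindent
{\bf Corollary.} {\it For every $\lambda>0$, the spectrum $(\lambda,0,-\lambda)$ is carried by a $C^\infty$ volume-preserving diffeomorphism of $\T^3$ that is mixing but not a K-system, and by one that is weakly mixing but not mixing.}
\medskip

Several ingredients have a history. Lemma 1 combines linked twist maps \cite{BE,Woj} with Katok's passage from the torus to a quotient sphere \cite{Katok79}. Singular return times are produced by slowing down a smooth flow, as in \cite{Koch}. Changing return times to obtain a prescribed system is the theme of Kakutani equivalence \cite{ORW}, and was done with smooth flows on open surfaces in \cite{AOW}. The step we believe to be new is the cancellation in Sec.~\ref{sec:c}, which lets hyperbolic motion coexist with a prescribed factor on a set of full volume.

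\section{Smooth mixed behaviors}

We build a flow on $\T^3$ whose orbits pass repeatedly through a box $[0,1]\times\T\times\T$, with coordinates $(t,z,w)$. Between two passages $z$ is rotated, a time $r(z)$ elapses, and $w$ is turned by $v(z)$. The map $F$ is the time-one map of this flow, followed by a Bernoulli map $K$ of the annuli $z=\text{const}$ in the box.

If $r$ were integer valued and $v=0$, then $F$ would carry annuli to annuli, and their motion would be a factor of zero entropy. A smooth $r$ must pass through non-integer values, and there the annuli return out of step and are cut by $K$. We undo this damage exactly, using a half turn of $w$ that reverses $K$. The repair causes new damage on a much thinner set, which is repaired in turn, and so on. The repairs are made where the flow is very slow, so that the limit is smooth.

\subsection{A reversible substitute for the baker map}

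\noindent
{\bf Lemma 1.} {\it Let $\iota(t,w)=(t,w+\frac12)$. For every $h>0$ there is an area-preserving $C^\infty$ diffeomorphism $K$ of $[0,1]\times\T$ that is Bernoulli of entropy $h$, is infinitely tangent to the identity along the boundary, and satisfies $\iota K\iota=K^{-1}$.}

\medskip\noindent
{\it Proof.} Let $\varphi$ be smooth and odd, with $\varphi(s+\frac12)=\varphi(s)+1$. Suppose that $\varphi'$ is positive outside $\frac12\Z$ and vanishes to infinite order on $\frac12\Z$. On $\T^2$ put
\[
K_0(x,y)=(x',\,y+\varphi(x')),\qquad x'=x+\varphi(y).
\]
This is a horizontal shear followed by a vertical one. The quarter turn $S(x,y)=(-y,x)$ conjugates each shear to the inverse of the other. So $SK_0S^{-1}=K_0^{-1}$, and $K_0$ commutes with $S^2=-\mathrm{id}$. At the four fixed points of $-\mathrm{id}$, the map $K_0$ is infinitely tangent to the identity.

The derivative is
$\left(\begin{smallmatrix}1&a\\ b&1+ab\end{smallmatrix}\right)$, where $a=\varphi'(y)$ and $b=\varphi'(x')$ are nonnegative, and positive almost everywhere. The lower right entry of $DK_0^n$ is supermultiplicative, so the top exponent is positive almost everywhere. Vectors whose components have product $\ge0$ never shrink under forward iteration, and those with product $\le0$ never shrink under backward iteration. Hence unstable manifolds lift to strictly increasing curves in $\R^2$, and stable manifolds to strictly decreasing ones.

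If both coordinate increments along an increasing arc are at least $\epsilon$, then $K_0$ enlarges each by at least $\min_s(\varphi(s+\epsilon)-\varphi(s))>0$. By Poincar\'e recurrence, both halves of almost every unstable manifold are therefore unbounded in both coordinates. The same holds for stable manifolds. So for almost every pair of points, the unstable manifold of the first crosses the stable manifold of the second transversally. The Hopf argument, with Pesin's absolute continuity theorem, shows that all powers of $K_0$ are ergodic. Thus $K_0$ is Bernoulli \cite{Pesin}.

The entropy of $K_0$ equals its top exponent \cite{Pesin}, which is
\[
\inf_n\frac1n\int\log\|DK_0^n\|=\sup_n\frac1n\int\log(DK_0^n)_{22}.
\]
The two sides agree by the subadditive ergodic theorem and recurrence. Indeed, if the first and last factors of a product have all entries at least $\epsilon$, its lower right entry is at least $\epsilon^2$ times the largest entry of the product of the middle factors. The entropy is therefore continuous in $\varphi$ for the $C^1$ topology. It is at most $2\int_0^1\log(1+\varphi')$, which can be made arbitrarily small. The admissible $\varphi$ form a convex set, so all small positive entropies occur. Replacing $K_0$ by a power, we obtain the entropy $h$.

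The quotient $\T^2/\langle S\rangle$ is a sphere with cone points of orders $4,4,2$. Near a point of order $k$ with polar coordinates $(\varrho,\theta)$, use $(\varrho/\sqrt k,k\theta)$ as new polar coordinates. The area form then becomes smooth. By Moser's theorem \cite{Moser} we may identify the quotient with a round sphere whose poles are the points of order four. Cylindrical projection identifies the complement of the poles with $(0,1)\times\T$, preserving normalized area.

The surface $\T^2/\langle-\mathrm{id}\rangle$ is a double cover of this sphere, branched exactly at the poles. With the branch points removed it is again $(0,1)\times\T$, and $S$ acts as $\iota$. Let $K$ be the map induced by $K_0$. The derivatives of our coordinate changes and of their inverses grow at most like negative powers of the distance to the four special points. Since $K_0$ is infinitely tangent to the identity there, $K$ is smooth and has the stated behavior at the boundary. As a two-to-one factor of $K_0$, it is Bernoulli with the same entropy \cite{Orn}. $\square$

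\medskip
Extend $K$ periodically in $t$ to $\R\times\T$. For $c=(r,v)\in\R^2$ write
\[
[c](t,w)=(t-r,\,w+v),
\]
and call $r$ the {\it delay}. Put $\tau=[(1,0)]$ and $\jj=(0,\frac12)$, so that $\iota=[\jj]$. Let $\Lambda=\Z\times\frac12\Z$, and let $\Gamma$ be the group generated by $K$, $\tau$ and $\iota$. The map $\tau$ commutes with $K$ and with every $[c]$.

Let $P=\tau^HK^E$ and $g\in\Gamma$, and put $X(c)=g^{-1}[c]g$. The involution $X(\jj)$ conjugates $K$ to $K^{-1}$, so $X(\jj)PX(\jj)P=PX(\jj)PX(\jj)=\tau^{2H}$. It follows that, for every $c\in\R^2$ and every map $W$ commuting with $\tau$,
\begin{align}
PX(\jj-c)\cdot PX(\jj)\cdot PX(c)W&=\tau^{2H}PW,\label{after}\\
PWX(c)\cdot PX(\jj)\cdot PX(\jj-c)&=\tau^{2H}PW.\label{before}
\end{align}
So an arbitrary translation can be removed by two later factors, or by two earlier ones.

\subsection{The rotation}

Merging consecutive stages of the rank-one construction does not change $T$. Start from a tower with $h_0\ge4$, set $p_{-1}=h_{-1}=1$, and end each merged stage as soon as its cutting number satisfies
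\be
p_n\ge2^{n+6}p_{n-1}.
\label{grow}
\ee
From now on $p_n,s_{n,i},h_n$ refer to the merged stages. Then
\be
\log h_n\ge\text{const}\cdot n^3,\qquad h_{n+1}=h_n^{1+o(1)}.
\label{heights}
\ee
The first statement follows from (\ref{grow}). For the second, (\ref{sub}) and the stopping rule give $\log p_n-\log p_{n-1}\le O(n)+o(\log h_{n+1})=o(\log h_{n+1})$. For every fixed $k$ it follows that
\[
\log h_{n+1}\ge\log(p_n\cdots p_{n-k+1})\ge k\log p_n-o(\log h_{n+1}).
\]
Hence $\log p_n=o(\log h_{n+1})$. Finiteness of the measure gives $\sum s_n/h_{n+1}<\infty$, so $h_{n+1}/(p_nh_n)\to1$, and (\ref{heights}) follows.

Put
\[
\ell_n=7p_{n-1},\qquad p_n'=p_n-5\ell_n,\qquad b_n=\ell_n+p_n'+2.
\]
Then $\ell_n\le p'_n<b_n\le p_n$ and $\sum\ell_n/p_n<\infty$. Define
\[
\delta_{-1}=1,\qquad \frac{\delta_n}{\delta_{n-1}}=\cfrac1{b_n-\cfrac1{b_{n+1}-\cdots}},\qquad \alpha=\delta_0,
\]
and $q_{-1}=0$, $q_0=1$, $q_{n+1}=b_nq_n-q_{n-1}$. Then $\delta_{n+1}=b_n\delta_n-\delta_{n-1}$ and $q_n\alpha=\delta_n \bmod1$. In particular $\alpha$ is irrational. From $b_n-1<\delta_{n-1}/\delta_n<b_n$ we get
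\be
\ell_n\delta_n\le\tfrac12\delta_{n-1},\qquad
\frac1{h_{n+1}}\le\delta_n\le\frac{C}{p_0\cdots p_n}\le\frac{C'}{h_{n+1}}.
\label{delta}
\ee

An {\it $n$-pass} is an orbit segment of $z\mapsto z+\alpha$ from a point $\zeta\in I_n=[0,\delta_{n-1})$ to its first return to $I_n$. There are two kinds. If $\zeta<\delta_{n-1}-\delta_n$, the pass is {\it long}: it has $q_n$ steps and ends at $\zeta+\delta_n$. Otherwise it is {\it short}: it has $q_n-q_{n-1}$ steps and ends at $\zeta+\delta_n-\delta_{n-1}$. This follows by induction from the recursions above, together with the following description. The $(n+1)$-pass from $\zeta$ consists of the $n$-passes from $\zeta+k\delta_n$, $k=0,1,\dots$, which we call its {\it subpasses}. A long pass has $b_n$ subpasses and a short one has $b_n-1$. In both cases only the last subpass is short.

\subsection{Delays and their cancellation}
\label{sec:c}

Given $c:\T\to\R^2$, the {\it step} at $z$ is the map $K[c(z)]$. The {\it product} along an orbit segment is the composition of its steps, with later steps on the left.

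Fix a smooth nonincreasing function $\kappa$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[
\kappa_n(\zeta)=\kappa(\zeta/\delta_n),\qquad
\chi_n(\zeta)=\kappa_{n+1}(\zeta-\delta_n)-\kappa_{n+1}(\zeta).
\]
Thus $\chi_n$ equals $1$ on $[\delta_{n+1},\delta_n]$ and vanishes outside $(0,\delta_n+\delta_{n+1})$.

We construct smooth functions $c_n=(r_n,v_n):\T\to\R^2$ with $r_n\ge0$. At stage $n$ we also have times $0\le t_1<\dots<t_L<q_n$, called {\it marks}, with $1\le L\le p_{n-1}$. One mark is distinguished and denoted by $t_*$. The induction hypothesis concerns the products for
\[
c^{(n)}=(4,0)+c_0+\dots+c_{n-1}.
\]
To add $x$ at time $t$ of the pass from $\zeta$ means to replace $c^{(n)}(\zeta+t\alpha)$ by $c^{(n)}(\zeta+t\alpha)+x$.

\begin{itemize}
\item[(i)] All long $n$-passes with $\zeta\ge\delta_n$ have the same product $P_n=\tau^{H_n}K^{E_n}$. All short $n$-passes have the same product $Q_n$, of the same form. In both, the exponent of $\tau$ lies in $[0,h_n]$, and that of $K$ lies between $1$ and the number of steps.

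\item[(ii)] There is $g_*\in\Gamma$ such that, on every long $n$-pass with $\zeta\ge\delta_n$, adding $x\in\R^2$ at time $t_*$ changes the product to $P_ng_*^{-1}[x]g_*$.

\item[(iii)] There are $g_i\in\Gamma$ and $a_i\in\Lambda\cap([-h_n,h_n]\times[-n,n])$ with the following property. If $0\le\zeta\le\frac12\delta_{n-1}$ and arbitrary $x_i\in\R^2$ are added at the times $t_i$, the product of the $n$-pass from $\zeta$ is
\[
P_nX_L\bigl(x_L+\kappa_n(\zeta)a_L\bigr)\cdots X_1\bigl(x_1+\kappa_n(\zeta)a_1\bigr),
\qquad X_i(c)=g_i^{-1}[c]g_i.
\]

\item[(iv)] If $n\ge1$, then $r_{n-1}\ge h_{n-2}$ on $I_n+t_*\alpha$. If $n\ge2$, then on each interval $[0,\frac12\delta_{n-1}]+t_i\alpha$ we have $r_m\ge h_{m-1}$ for $m=n-1$ or for $m=n-2$.
\end{itemize}

For $n=0$ take the single mark $0$, with $a_1=0$, $g_1=g_*=\mathrm{id}$ and $P_0=Q_0=\tau^4K$.

\medskip\noindent
{\it Definition of $c_n$.} Put $R=(h_{n-1},0)$ and $N=4L+2$, so that $N+1\le\ell_n$. To {\it place} a compactly supported function $f$ at mark $t$ in subpass $k$ means to form the function $t\alpha+k\delta_n+\zeta\mapsto f(\zeta)$ on $\T$. Let $c_n$ be the sum of the following terms.

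(a) {\it Plateaus.} At every mark, in subpass $0$, place $\bigl(\kappa_n(\zeta-N\delta_n)-\kappa_n(\zeta)\bigr)R$.

(b) {\it Cancelling terms.} For $1\le i\le L$, at the mark $t_i$, place
\[
\begin{array}{ll}
\chi_n\,\jj&\text{in subpasses }2(L-i)+1\text{ and }N-2i+1,\\[2pt]
\chi_n\bigl(\jj+(2h_n,0)-\kappa_n\,(a_i-R)\bigr)\quad&\text{in subpass }2(L-i)+2,\\[2pt]
\chi_n\bigl(\jj+(2h_n,0)-\kappa_nR\bigr)&\text{in subpass }N-2i.
\end{array}
\]

(c) {\it Spacers.} For $0\le i<p_n'$, at the mark $t_*$, place $\chi_n\,(D_i,0)$ in subpass $\ell_n+i$. Here
\[
D_i=h_n-H_n+s_{n,i-1},\qquad s_{n,-1}=0.
\]
We call these $p'_n$ subpasses {\it good}.

\medskip
All delays are nonnegative. They are at most $4h_n$ in (b) and at most $h_{n+1}$ in (c). The terms (a) and (b) are supported in the intervals $[0,\ell_n\delta_n]+t_i\alpha$, so by (\ref{delta}) they lie in the range of (iii). The terms (c) are supported in $[\ell_n\delta_n,\delta_{n-1}-\delta_n)+t_*\alpha$. In particular, short $n$-passes are unaffected.

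\medskip\noindent
{\it Proof of (i) and (ii) for $n+1$.} Consider the $(n+1)$-pass from $\zeta\in[\delta_{n+1},\delta_n)$, and write $\bar\kappa=\kappa_n(\zeta)$. Each term (b) or (c) is felt only in the subpass where it was placed, and there $\chi_n=1$. A plateau contributes $R-\bar\kappa R$ in subpass $0$, then $R$ in subpasses $1,\dots,N-1$, and $\bar\kappa R$ in subpass $N$.

Integer delays commute with everything. Up to powers of $\tau$ that do not depend on $\zeta$, (iii) therefore gives the products
\[
P_nX_L\bigl(\bar\kappa(a_L-R)\bigr)\cdots X_1\bigl(\bar\kappa(a_1-R)\bigr)
\quad\text{and}\quad
P_nX_L(\bar\kappa R)\cdots X_1(\bar\kappa R)
\]
for subpasses $0$ and $N$. Subpass $2L+1$ gives $P_n$. Each of the other subpasses before $N$ gives $P_nX_i(\jj)$, $P_nX_i(\jj-\bar\kappa(a_i-R))$ or $P_nX_i(\jj-\bar\kappa R)$, according to (b).

By (\ref{after}), subpasses $1,2$ remove the factor $X_L$ from subpass $0$, subpasses $3,4$ remove $X_{L-1}$, and so on. By (\ref{before}), subpasses $N-1,N-2$ remove $X_1$ from subpass $N$, subpasses $N-3,N-4$ remove $X_2$, and so on. Thus each of the three groups of subpasses
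\[
\{0,\dots,2L\},\qquad\{2L+1\},\qquad\{2L+2,\dots,N\}
\]
has product $P_n$ times a power of $\tau$, independently of $\zeta$. The good subpasses have products $\tau^{D_i}P_n$. All remaining subpasses have product $P_n$, except the last, which has product $Q_n$.

This proves that $P_{n+1}$ and $Q_{n+1}$ exist. The cancellations only lower the exponent of $K$, so the bounds on it in (i) persist, and
\be
0\le E_{n+1}-p_n'E_n\le q_{n+1}-p_n'q_n.
\label{E}
\ee
Each of the first $\ell_n$ subpasses adds between $0$ and $H_n+Lh_{n-1}+2h_n\le4h_n$ to the exponent of $\tau$. The good subpasses together add between $p_n'h_n$ and $p_n'h_n+s_n$. At most two subpasses remain. Since $4\ell_n+2\le5\ell_n$,
\be
p_n'h_n\le H_{n+1}\le h_{n+1},
\label{H}
\ee
and the same holds for $Q_{n+1}$. This proves (i).

Let the new distinguished mark be $(2L+1)q_n+t_1$. Adding $x$ there multiplies the product of subpass $2L+1$ on the right by $X_1(x)$. The products before and after this subpass are fixed elements of $\Gamma$, so (ii) holds.

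\medskip\noindent
{\it Proof of (iii) and (iv) for $n+1$.} Whenever a term (b) or (c) was placed at mark $t$ in subpass $k$, declare $t+kq_n$ and $t+(k+1)q_n$ to be new marks. There are at most $8L+p_n'+1\le p_n$ of them, and they include the new distinguished mark.

Let $0\le\zeta\le\frac12\delta_n$. Then $\kappa_n(\zeta)=1$ and $\kappa_n(\zeta+\delta_n)=0$. So the plateaus and the old terms $\kappa_na_i$ contribute constant elements of $\Lambda$ in every subpass. A term (b) or (c) placed in subpass $k$ contributes $(1-\kappa_{n+1}(\zeta))y$ in that subpass and $\kappa_{n+1}(\zeta)y'$ in the next, with constants $y,y'\in\Lambda$.

Apply (iii) to subpasses $0,\dots,N$, and (i) and (ii) to the others. With vectors $x$ added at the new marks, the whole product becomes a word in fixed elements of $\Gamma$ and in translations $[x+\kappa_{n+1}(\zeta)a]$, one for each new mark, in order of time. It equals $P_{n+1}$ when all $x$ vanish and $\zeta\ge\delta_{n+1}$. Moving the fixed elements to the left gives the form required in (iii).

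Each new vector $a$ is a difference $y'-y$, coming from two consecutive subpasses, where one term may be absent. Both delays lie in $[0,h_{n+1}]$, and the second components differ by at most $n+1$. This gives the bound on $a$.

The new marks arising from (b) lie in subpasses $1,\dots,N$. On the intervals attached to them in (iv), the plateau equals $R$. It also equals $R$ on the whole interval attached to the new distinguished mark. The intervals attached to the marks arising from (c) lie in $I_n+t_*\alpha$, where the old (iv) applies. This proves (iv) and completes the induction.

\subsection{The diffeomorphism}

We need three consequences of the construction. First, at most three terms of $c_n$ overlap at any point. So for each fixed $k$, (\ref{heights}) and (\ref{delta}) give
\be
\|\partial_z^kr_n\|_\infty\le h_n^{k+1+o(1)},\qquad \|\partial_z^kv_n\|_\infty\le h_n^{k+o(1)}.
\label{der}
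\ee
Second, integrating the three kinds of terms gives
\[
\int r_n\le\delta_n\bigl(3\ell_nh_n+p_n(h_n-H_n)+s_n\bigr)
\le C\Bigl(\frac{\ell_n}{p_n}+1-\frac{H_n}{h_n}+\frac{s_n}{h_{n+1}}\Bigr).
\]
By (\ref{H}), $1-H_{n+1}/h_{n+1}\le5\ell_n/p_n+s_n/h_{n+1}$. Hence
\be
\sum_n\int r_n<\infty.
\label{int}
\ee
Third, by (iv), for $n\ge2$,
\be
z\in\supp c_n\ \Longrightarrow\ r_m(z)\ge h_{m-1}\ \text{ for }m=n-1\text{ or }m=n-2.
\label{deep}
\ee
The closed sets $\supp c_n\cup\supp c_{n+1}$ therefore decrease. Their measure tends to zero, since $|\supp c_n|\le p_{n-1}\delta_{n-1}$. So the sum
\[
c=(r,v)=(4,0)+\sum_nc_n
\]
is locally finite on an open set $U\subset\T$ of full measure.

Let
\[
\mathcal M=[-2,2]\times\T\times\T\big/\bigl((2,x,w)\sim(-2,x+\alpha,w)\bigr),
\]
with coordinates $(u,x,w)$. Let $\beta$ be the bump function on $[-1,1]$ that is proportional to $\exp(-1/(1-u^2))$ and has integral one. Put $\beta_n(u)=\beta(u/d_n)/d_n$, where $d_n=\frac12+\frac1{n+2}$. For each $k$, the $\beta_n$ are uniformly bounded in $C^k$. By (\ref{heights}), for $m<n$,
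\be
\beta_m\ge\text{const}\cdot e^{-(n+1)(n+2)}=h_n^{-o(1)}\quad\text{on }\supp\beta_n.
\label{bump}
\ee
Define
\[
\rho_n=1+\sum_{m<n}\beta_m(u)r_m(z),\qquad
\gamma_n=\sum_{m<n}\beta_m(u)v_m(z),\qquad
\mu_n(u)=\int_0^1\rho_n\,dz.
\]
The vector field $V_n=\rho_n^{-1}(\partial_u+\gamma_n\partial_w)$ preserves $\rho_n\,du\,dz\,dw$. Transport it to $\mathcal M$ by the substitution
\[
x=x_n(u,z)=\frac1{\mu_n(u)}\int_0^z\rho_n(u,z')\,dz'.
\]
It then preserves $\mu_n(u)\,du\,dx\,dw$, and its components in the coordinates $(u,x,w)$ are
\be
\rho_n^{-1},\qquad\rho_n^{-1}\partial_ux_n,\qquad\rho_n^{-1}\gamma_n.
\label{comp}
\ee
For $|u|\ge1$ we have $x=z$ and $V_n=\partial_u$, so $V_n$ is compatible with the gluing.

\medskip\noindent
{\bf Lemma 2.} {\it For every $k$, the fields $V_n$ are uniformly bounded in $C^k(\mathcal M)$.}

\medskip\noindent
{\it Proof.} Say that a sequence $f_n(u,z)$ has {\it order} $\sigma$ if, for all $j,k\ge0$ and $\epsilon>0$,
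\[
|\partial_u^j\partial_z^kf_n|\le C_{j,k,\epsilon}\,\rho_n^{\sigma+k+\epsilon}
\]
uniformly in $n$. Orders add under multiplication. The operator $\partial_u$ preserves the order, and $\partial_z$ raises it by one.

Given $(u,z)$, let $m<n$ be the largest index with $u\in\supp\beta_m$ and $z\in\supp c_m$. Terms with larger index vanish near this point. If there is no such index, or if $m\le1$, the derivatives of $\rho_n$ and $\gamma_n$ at this point are bounded by constants. Otherwise (\ref{deep}), (\ref{bump}) and (\ref{heights}) give
\[
\rho_n(u,z)\ge h_m^{-o(1)}h_{m-3}=h_m^{1-o(1)}.
\]
Comparison with (\ref{der}) shows that $\rho_n$ has order $1$ and $\gamma_n$ has order $0$. By the chain rule, $\rho_n^{-1}$ has order $-1$.

By (\ref{int}), all $u$-derivatives of $\mu_n$, $\mu_n^{-1}$ and $x_n$ are uniformly bounded. Since $\partial_zx_n=\rho_n/\mu_n$ has order $1$, the sequence $\partial_ux_n$ has order $0$. So the components (\ref{comp}) have order $-1$. The partial derivatives with respect to $x$ and $u$ in the coordinates $(u,x)$ are
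\[
\mu_n\rho_n^{-1}\partial_z\qquad\text{and}\qquad\partial_u-(\partial_ux_n)\,\mu_n\rho_n^{-1}\partial_z .
\]
Both preserve the order. Every derivative of (\ref{comp}) on $\mathcal M$ thus has order $-1$, and is bounded because $\rho_n\ge1$. $\square$

\medskip
A subsequence of $V_n$ converges in $C^\infty$ to a field $V$. By (\ref{int}), $\mu_n$ converges in $C^\infty$ to a function $\mu\ge1$, and $V$ preserves $\mu(u)\,du\,dx\,dw$. Replacing $x$ by $x+\alpha(u+2)/4$ and reparametrizing $u$ identifies $\mathcal M$ and its normalized volume with the standard $\T^3$.

Also by (\ref{int}), $x_n(u,\cdot)$ converges to an absolutely continuous homeomorphism of the circle. Over $U$ the functions $\rho_n,\gamma_n$ are locally eventually equal to their limits $\rho,\gamma$, and $x_n$ converges locally in $C^\infty$. So $(u,z,w)$, with $z\in U$, are smooth coordinates on a set of full volume, and in them
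\[
V=\rho^{-1}(\partial_u+\gamma\,\partial_w).
\]
An orbit keeps $z$ fixed while it travels from $u=-2$ to $u=2$. It takes the time $\int\rho\,du=r(z)$ and turns $w$ by $\int\gamma\,du=v(z)$.

Let $\mathcal B$ be the box $-2\le u<-1$, with $t=u+2$. Let $\hat K$ act on $\mathcal B$ by applying $K$ to $(t,w)$, and as the identity elsewhere. By Lemma 1, $\hat K$ is a $C^\infty$ volume-preserving diffeomorphism. With $\Phi$ the time-one map of $V$, define
\[
F=\hat K\circ\Phi .
\]

\subsection{Its ergodic type}

The flow needs exactly one unit of time to cross $\mathcal B$. Hence $F$ visits $\mathcal B$ once on each circuit, and its first return map is
\[
(z,\xi)\mapsto\bigl(z+\alpha,\ \tau^{-m}K[c(z)]\,\xi\bigr),\qquad \xi=(t,w).
\]
The return time $m$ is the unique integer that puts the image in $[0,1)\times\T$. Consequently, if the product along an orbit segment of the rotation is $\tau^\vartheta K^e$, then $F$ takes exactly $\vartheta$ iterations to follow that segment, and it maps $\xi$ to $K^e\xi$.

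Let $\Omega=\prod_n\{0,\dots,p_n'-1\}$, with the uniform product measure. Let $\omega\mapsto\omega'$ be the odometer, which adds one to the first digit and carries. For $\omega=(i_0,i_1,\dots)$ put
\[
z_n(\omega)=\sum_{m\ge n}(\ell_m+i_m)\delta_m,\qquad J_n(\omega)=\sum_{m<n}(\ell_m+i_m)q_m .
\]
Then $\ell_n\delta_n<z_n\le(b_n-2)\delta_n$, so $z_n$ starts a long $n$-pass to which (i) applies. Moreover $z_0=z_n+J_n\alpha \bmod 1$, and $t_*\le J_n<q_n$ for the distinguished mark of stage $n$.

The set $Z=z_0(\Omega)$ is a decreasing intersection of unions of $p_0'\cdots p_n'$ intervals of length $\delta_n$. Its measure is at least $\prod p_n'/b_n>0$. The parts of $Z$ in these intervals are translates of each other, so normalized Lebesgue measure on $Z$ corresponds to the product measure on $\Omega$. The points of $Z$ on the $n$-pass from $z_n(\omega)$ are exactly those whose digits agree with $\omega$ from index $n$ on, and they occur in odometer order. Thus the first return of the rotation to $Z$, and hence to $Z+\alpha$, is the odometer.

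Put $\sigma_m(i)=ih_m+s_{m,0}+\dots+s_{m,i-1}$. We claim that, for $c^{(n)}$, the first $J_n(\omega)+1$ steps of any long $n$-pass with $\zeta\ge\delta_n$ have product
\be
\tau^{\sum_{m<n}\sigma_m(i_m)}\,K^{\sum_{m<n}i_mE_m}\;\Pi_n ,
\label{partial}
\ee
where $\Pi_n$ is a product of powers of $\tau$ and $K$ depending only on $n$. For $n=0$ take $\Pi_0=\tau^4K$. The first $J_{n+1}+1$ steps of an $(n+1)$-pass consist of three parts:
\begin{itemize}
\item the first $\ell_n$ subpasses, whose product is a fixed product of powers of $\tau$ and $K$;
\item $i_n$ complete good subpasses;
\item the first $J_n+1$ steps of the next good subpass, which include the delay $D_{i_n}$ because $t_*\le J_n$.
\end{itemize}
Since $i_nH_n+D_0+\dots+D_{i_n}=\sigma_n(i_n)+h_n-H_n$, the claim follows by induction.

Now suppose that $\omega$ and $\omega'$ agree from index $n$ on, and consider the steps from $z_0(\omega)+\alpha$ to $z_0(\omega')+\alpha$. For every $m\ge n$ they lie in the $m$-pass from $z_m>\ell_m\delta_m$, after its distinguished mark. There $c_m$ vanishes. So their product for $c$ equals their product for $c^{(n)}$. By (\ref{partial}) it is $\tau^{\vartheta(\omega)}K^{e(\omega)}$, with
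\[
\vartheta(\omega)=\sum_m\bigl(\sigma_m(i_m')-\sigma_m(i_m)\bigr),\qquad
e(\omega)=\sum_m(i_m'-i_m)E_m .
\]
If the carry stops at index $k$, then $e=1+\sum_{m<k}(E_{m+1}-p_m'E_m)$. The number of steps is given by the same expression with $q$ in place of $E$. Each step takes at least one iteration of $F$, so (\ref{E}) yields
\be
1\le e(\omega)\le\vartheta(\omega).
\label{e}
\ee

The rotation is ergodic, so almost every orbit of $F$ meets the part of $\mathcal B$ over $Z+\alpha$. Therefore $F$, with its full volume, is isomorphic to the tower of height $\vartheta(\omega)$ over
\[
(\omega,\xi)\mapsto(\omega',K^{e(\omega)}\xi).
\]

Let $T$ act on the probability space $(Y,\nu)$. Consider the points in the base of its initial tower that lie, at every stage $n$, in one of the first $p_n'$ columns. They form a set of positive measure, since $\prod p_n'/p_n>0$, and their column numbers identify this set with $\Omega$. The point $\omega$ has height $\sum_{m<n}\sigma_m(i_m)$ in the $n$th tower. So $T$ is the tower over the odometer with the {\it same} height function $\vartheta$.

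Using (\ref{e}), let $A\subset Y$ consist of the lowest $e(\omega)$ levels above each $\omega$. Spreading the factors of $K^{e(\omega)}$ over these levels shows that $F$ is isomorphic to
\be
(y,\xi)\mapsto\bigl(Ty,\ K^{1_A(y)}\xi\bigr).
\label{skew}
\ee
The number $\nu(A)>0$ does not depend on $K$. We may therefore choose $K$ in Lemma 1 with entropy $\lambda/\nu(A)$.

Take a finite independent generator for $K$. Let $\mathcal P$ be the partition that records the symbol of $\xi$ when $y\in A$, and a blank otherwise. Given $y$, the successive $\mathcal P$-symbols are independent, and together with $y$ they determine $\xi$. By the zero-one law, invariant sets of (\ref{skew}) depend only on $y$, so the system is ergodic. Its entropy is $\nu(A)h(K)=\lambda$.

We now use Thouvenot's relative isomorphism theory \cite{Th,Kieffer}; see also \cite[Sec.~1]{AGTW}. Suppose that an ergodic system is generated by a factor of finite entropy and a finite partition that is very weak Bernoulli relative to that factor. Then the system is the direct product of the factor and a Bernoulli shift. The hypothesis holds in particular when the iterates of the partition are conditionally independent given the factor, as they are here. Hence $F$ is isomorphic to the product of $T$ and the Bernoulli shift of entropy $\lambda$.

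Finally, the exponents of $F$ are constant almost everywhere and have sum zero. If none vanished, Pesin's theorem would force the Pinsker factor to be finite, whereas it is $T$. So the exponents are $\lambda',0,-\lambda'$ for some $\lambda'\ge0$, and Pesin's entropy formula gives $\lambda'=\lambda$. This proves the Theorem. $\square$

\section{Discussion}

For $\lambda=\log2$, the Theorem says that van Beijeren's product of the baker map with $f$ has a $C^\infty$ model in the same dimension whenever $f$ is a rank-one map satisfying (\ref{sub}). This includes a mixing $f$, although no smooth one-dimensional system can play that role. The factor appears only after a measurable change of variables.

The result is sharp in both the dimension and the number of zero exponents. Without zero exponents, Pesin's theorem allows only a finite Pinsker factor. The same is true for ergodic surface diffeomorphisms of positive entropy, whose exponents cannot vanish. With one zero exponent the spectrum no longer determines the level in the hierarchy. The single spectrum $(\lambda,0,-\lambda)$ occurs for maps that are ergodic but not weakly mixing (take an odometer for $T$), weakly mixing but not mixing, and mixing but not K. It also occurs for Bernoulli maps, such as suitable time maps of geodesic flows on hyperbolic surfaces \cite{OW}. Multiplying $F$ by a hyperbolic toral automorphism gives examples with the same Pinsker factor and exactly one zero exponent in every dimension at least five.

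The construction has limits. It uses flat functions throughout, so it gives no real-analytic example. Condition (\ref{sub}) is what allows the slow regions of two earlier stages to absorb the derivatives of the next, and we do not claim that it describes all Pinsker factors possible in dimension three.

\end{document}
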